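\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathcal L}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\tf}{\widetilde f}
\newcommand{\tM}{\widetilde M}
\newcommand{\hM}{\widehat M}
\newcommand{\oL}{\overline L}
\newcommand{\oR}{\overline R}

\title[Geodesic tracking in every isotopy class]{Geodesic tracking for zero-entropy surface homeomorphisms in every isotopy class}
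\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1986 Handel proposed that the orbits of a zero-entropy surface homeomorphism are tracked by a geodesic lamination while they stay away from the fixed points. We prove this with no assumption on the isotopy class, the fixed point set or the regularity, and relative to any finite invariant set with hyperbolic complement. After passing to a power, every orbit segment that keeps away from the essential components of the fixed point set splits into boundedly many pieces, each of which is bounded or moves monotonically, at bounded distance, along a leaf or around a puncture. The proof combines foliated Brouwer theory with a bound on how often an orbit can traverse the Dehn twists of the map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Seen from far away, a surface homeomorphism of zero topological entropy is expected to resemble a flow. Handel made this precise in \cite[Theorem 2.5]{Han86}: one geodesic lamination should track all orbits, at least while they are far from the fixed points. His preprint was never published. Its methods grew into homotopy Brouwer theory \cite{Han99}, but both \cite[\S1.6]{GGL} and \cite{Sch} record that the tracking statement has no accepted proof.

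Several cases are understood. Franks and Handel associated geodesics with birecurrent orbits of diffeomorphisms without periodic points \cite{FH03}, and they described smooth area-preserving maps of zero entropy in genus zero \cite{FH12}. Using forcing theory, Le Calvez and Tal obtained rotation numbers in the annulus and a structure theorem for the non-wandering set on the sphere \cite{LT18,LT22}. In higher genus, following \cite{GM}, Garc\'ia-Sassi, Guih\'eneuf and Lessa proved an ergodic form of Handel's statement for maps isotopic to the identity \cite{GGL}. Their lamination tracks, up to a sublinear error, almost every orbit of every ergodic measure with positive rotation speed. Guih\'eneuf and Tal proved bounded deviation theorems relative to these tracking geodesics \cite{GT1,GT2}.

The general statement raises three further difficulties. An orbit may travel far at zero speed, unseen by any invariant measure. The fixed point set may be essential, with a complement of infinite type. Finally, the map may twist along closed curves, and then no power of it is isotopic to the identity and no transverse foliation is available on the surface. This paper deals with all three. Our starting point is Schuback's idea \cite{Sch} that the leaves of a Le Calvez foliation, taken up to isotopy, can replace Handel's machinery.

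\subsection*{Description of the results}

Let $f$ be a homeomorphism of a closed oriented surface $S$ with $h_{\rm top}(f)=0$. Let $P$ be a finite invariant set, possibly empty, such that $\Sigma=S\setminus P$ has negative Euler characteristic. Give $\Sigma$ a complete hyperbolic metric of finite area, with universal cover $\HH$. By Nielsen--Thurston theory (see \cite{Boy}), some power of $f$ is isotopic on $\Sigma$ to a product of non-trivial powers of Dehn twists along a finite, possibly empty, set $\RR$ of disjoint simple closed geodesics. \emph{We replace $f$ by such a power.}

The lifts to $\HH$ of the curves of $\RR$ are the \emph{walls}, and the closures of their complementary components are the \emph{domains}. Each domain $V$ determines a lift $F_V$ of $f$, the one that fixes the ideal points of $V$. If $\RR=\varnothing$, the only domain is $\HH$ and $F_V$ is the canonical lift.

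Fix a closed horocycle around each cusp. We use the following terminology.
\begin{itemize}
\item A \emph{rail} of a compact geodesic lamination $\Lambda$ is a lift to $\HH$ of a leaf of $\Lambda$ or of one of the chosen horocycles.
\item A sequence $(y_t)$ in $\HH$, indexed by a subset of $\Z$, is \emph{$C$-tracked} by $\Lambda$ if it has diameter at most $C$, or if $d(y_t,\ell(s_t))\le C$ for some rail $\ell$, parametrized by length, and some monotone sequence $(s_t)$.
\item A connected component of $\Fix(f)\cap\Sigma$ is \emph{essential} if no closed disk of $\Sigma$ contains it.
\end{itemize}

\begin{thmx}\label{thm:A}
There is a geodesic lamination $\Lambda\supset\RR$ of $\Sigma$, a finite union of compact orientable minimal laminations, with the following property. For every compact set $K\subset\Sigma$ that meets no essential component of $\Fix(f)\cap\Sigma$, there are constants $N$ and $C$ such that:

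if $I\subset\Z$ is an interval and $f^t(x)\in K$ for all $t\in I$, then $I$ splits into at most $N$ intervals $J$, each with a domain $V$ and a lift $\widetilde x$ of $x$ for which $(F_V^t(\widetilde x))_{t\in J}$ stays within distance $C$ of $V$ and is $C$-tracked by $\Lambda$.
\end{thmx}

In particular, the theorem applies to every compact set without fixed points. On the sphere, an orientable minimal lamination is a closed curve. There the orbits wind monotonically around finitely many disjoint simple closed curves, whichever periodic orbits are marked and however they are linked. Some restriction on $K$ is to be expected, in view of the torus maps of \cite{KT}, whose orbits diffuse in all directions along a continuum of fixed points.

The choice of the domain $V$ is governed by our second theorem, which holds for whole orbits without any restriction.

\begin{thmx}\label{thm:B}
There is $r>0$ such that, for every $x\in\Sigma$, the integers split into at most $|\RR|+3$ intervals $J$, each with a domain $V$ and a lift $\widetilde x$ of $x$ satisfying $d(F_V^t(\widetilde x),V)\le r$ for all $t\in J$.
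\end{thmx}

Such a $V$ is a \emph{home domain} in the sense of Franks and Handel \cite{FH03,FH12}, who work with diffeomorphisms. When all fixed points are marked, we can also follow the orbits that go deep into the cusps.

\begin{corx}\label{cor:C}
Suppose that $f$ has no fixed point in $\Sigma$. There is a compact geodesic lamination $\Lambda$ such that every $x\in\Sigma$ has a domain $V$ and a lift $\widetilde x$ for which, as $t\to+\infty$, the points $F_V^t(\widetilde x)$ stay within distance $r$ of $V$ and converge to a point of $\partial\HH$. This point is parabolic or is an endpoint of a lifted leaf of $\Lambda$. The same holds as $t\to-\infty$.
\end{corx}

We know Handel's preprint only through the accounts cited above, so the precise formulation of these statements is ours. The constants $N$, $C$ and $r$ are not effective.

Section \ref{sec:twist} proves Theorem \ref{thm:B}. The twisting curves can be traversed in one direction only, and an orbit that traverses one of them twice leads to positive entropy by a path-stretching argument in the manner of \cite{KY}. Sections \ref{sec:tame}--\ref{sec:identity} treat maps isotopic to the identity on an arbitrary surface of finite genus. We perturb a transverse foliation until finitely many tame leaves detect all motion through a compact set, and we code orbits by the leaves they cross. Forcing shows that words which can be repeated never cross each other. The resulting language is then analyzed by counting return words, as one does for interval exchanges \cite{Vui}. Section \ref{sec:final} assembles the two parts.

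\section{Preliminaries}

\subsection{Lines and laminations}

A \emph{line} in an oriented plane is a properly embedded oriented copy of $\R$. We write $L(\lambda)$, $R(\lambda)$ for its sides and $\oL(\lambda)$, $\oR(\lambda)$ for their closures. We write $\lambda<\mu$ if $\oR(\lambda)\cap\oL(\mu)=\varnothing$, and then call $(\lambda,\mu)$ a \emph{pair}. It \emph{contains} the pair $(\lambda',\mu')$ if $\lambda\le\lambda'<\mu'\le\mu$.

Two pairs $(\lambda,\mu)$ and $(\lambda',\mu')$ \emph{cross} if the half-planes $\oR(\lambda)$, $\oR(\lambda')$, $\oL(\mu)$, $\oL(\mu')$ are pairwise disjoint and occur at infinity in this cyclic order or its reverse. Equivalently, they are disjoint and, between them, an arc from $\lambda$ to $\mu$ has intersection number $\pm1$ with an arc from $\lambda'$ to $\mu'$. Pairs that contain crossing pairs also cross.

We use two standard facts about compact geodesic laminations on hyperbolic surfaces of finite type (see \cite{CB} for background). The number of minimal components is bounded in terms of the topology. Also, an oriented minimal lamination that is not a closed leaf has a closed transversal crossed by all leaves in the same direction; it is obtained by closing up a leaf segment along a short transverse arc.

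\subsection{Lifts of a multitwist}\label{sec:lifts}

Every lift $F$ of a power of $f$ extends to $\partial\HH$. It therefore permutes the walls and the domains, and we denote this action by $F_\#$. There is $\kappa$ such that $F(w)$ lies within distance $\kappa$ of $F_\#w$ for every wall $w$ and every lift $F$ of $f$. The lift $F_V$ commutes with $\Stab(V)$ and induces a homeomorphism $f_V$ of $\Sigma_V=\HH/\Stab(V)$ that is isotopic to the identity. If $V^-$ and $V^+$ share the wall $w$, then
\[
F_{V^-}=T^kF_{V^+}
\]
for some $k\ge1$ and some generator $T$ of $\Stab(w)$. See \cite{FH03} for these facts.

Factor maps with countable fibres preserve measure-theoretic entropy. Hence a lift of $f$ to a covering space of $\Sigma$ has no invariant probability of positive entropy.

\subsection{Foliated Brouwer theory}

Let $M$ be a connected oriented surface, and fix an isotopy from the identity to a homeomorphism $f$ of $M$. Let $\tf$ be the associated lift to the universal cover $\tM$. The fixed points of $\tf$ project to the \emph{contractible} fixed points. We need four results. The reader may take a \emph{topological horseshoe} \cite{LT22} to be a particular kind of compact set, invariant under a power of the map, with positive entropy.

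\begin{theorem}[\cite{BCL}]\label{thm:max}
There are a closed set $X\subset\Fix(f)$ and an isotopy from the identity to $f$ that fixes $X$ pointwise and whose restriction to each component of $M\setminus X$ has no contractible fixed point.
\end{theorem}

\begin{theorem}[\cite{LC}]\label{thm:foliation}
If there is no contractible fixed point, then $M$ has an oriented topological foliation $\F$ whose lifted leaves are Brouwer lines: $\tf(\oL(\phi))\subset L(\phi)$.
\end{theorem}

Such a foliation is called \emph{transverse}. For $a,b\in\tM$, write $a\prec b$ if some path from $a$ to $b$ is positively transverse, that is, crosses the leaves from right to left. This relation is open and transitive, and it depends only on the leaves of $a$ and $b$. A foliation is transverse exactly when $z\prec\tf(z)$ for all $z$. Concatenating such paths along an orbit gives a \emph{transverse trajectory}.

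\begin{theorem}[{\cite[Theorem N]{LT22}}]\label{thm:horseshoe}
Suppose that a transverse trajectory in $\tM$ meets leaves $\phi<\phi'$, and that $(\phi,\phi')$ crosses its image under a deck transformation. Then $f$ has a topological horseshoe.
\end{theorem}

The hypothesis is a case of what \cite{LT22} calls an $\F$-transverse self-intersection. For the last result, say that $a$ is \emph{Birkhoff connected} to $b$ if every neighborhood of $a$ has a positive iterate that meets any given neighborhood of $b$.

\begin{theorem}[{\cite[Corollary C]{LT22}}]\label{thm:birkhoff}
Let a homeomorphism of the open annulus be isotopic to the identity and have no topological horseshoe. Then fixed points that form a cycle of Birkhoff connections all have the same rotation number.
\end{theorem}

\section{Proof of Theorem \ref{thm:B}}\label{sec:twist}

For an oriented wall $w$, let $\delta_w$ be the signed distance to $w$, positive on the left. For $x\in\HH$ and $n\in\Z$, put
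\[
\delta_w(x,n)=\delta_{F_\#^nw}(F^n(x)).
\]
This does not depend on the lift $F$ of $f$.

\begin{lemma}\label{lem:oneway}
There are $r\ge\kappa$ and an orientation of the curves of $\RR$ such that $\delta_w(x,n)>r$ implies $\delta_w(x,n')\ge-r$ for all $n'\ge n$.
\end{lemma}

\begin{proof}
Suppose that both orientations of some curve fail for every $r$. Let $w$ be a wall over it, with $V^\pm$, $T$ and $k$ as in \S\ref{sec:lifts}. Then $F_{V^+}$ acts on the closed annulus $(\overline\HH\setminus\partial w)/T$. Collapse to a point each boundary arc cut off by a wall of $V^+$ or $V^-$ other than $w$. The quotient is a closed annulus. The induced map fixes its two boundary circles pointwise, with rotation numbers $0$ and $-k$. By assumption, some point of each circle is Birkhoff connected to some point of the other.

Attach to each circle a collar $\R/\Z\times[0,1)$ carrying the map $(s,y)\mapsto(s+y,y)$. Any two points of the same circle are now Birkhoff connected. We obtain a cycle that meets both circles, so Theorem \ref{thm:birkhoff} gives a horseshoe, and hence an ergodic measure of positive entropy. This measure gives no mass to the collars, so it is carried by the covering space $\HH/T$. That contradicts \S\ref{sec:lifts}.
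\end{proof}

Say that the orbit of $x$ \emph{traverses} $w$ if $\delta_w(x,\cdot)$ takes a value below $-r$ and a value above $r$.

\begin{proposition}\label{prop:traverse}
An orbit traverses at most $|\RR|+2$ walls.
\end{proposition}

\begin{proof}
The walls traversed by an orbit are totally ordered by $<$. Indeed, if two of them had disjoint left sides or disjoint right sides, Lemma \ref{lem:oneway} would fail for one of them. Suppose that there are at least $|\RR|+3$. Then two of them, other than the first and the last, lie over the same curve. Moving along the orbit, we find walls
\[
a<w<gw<b,
\]
where $g$ is a deck transformation, together with a point $x_0$ and an integer $n_0>0$ such that
\[
\delta_a(x_0)<-r,\qquad \delta_b(F^{n_0}(x_0))>r.
\]
Here $F=F_{V^-}=T^kF_{V^+}$, and $V^-$, $V^+$ are the domains on the right and on the left of $w$. The walls between $w$ and $gw$ are traversed too, so they are oriented in the same way. Let $v^\pm$ be the walls of $V^\pm$ with $g^{-1}w\le v^-<w<v^+\le gw$, and put $H=R(v^-)$.

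For a wall $u$, let $L_u$ be the open set of points $y$ with $\delta_u(y,n)>r$ for some $n\le0$. Then $F(L_u)\subset L_{F_\#u}$, and $\delta_u\ge-r$ on $L_u$. Put
\[
E^-=g^{-1}T(L_b),\qquad E^+=g^{-1}(L_b)\cup\bigcup_{j\in\Z}T^j(L_{v^+}).
\]
The wall $g^{-1}Tb$ lies on the right of $w$, and the walls $g^{-1}b$ and $T^jv^+$ lie on its left. The left side of each of these walls is disjoint from $w$.

Let $\beta^-$ be a geodesic ray from $x_0$ in $\{\delta_a<-r\}$. Let $\beta^+$ be the preimage under $F^{n_0}$ of a geodesic ray from $F^{n_0}(x_0)$ in $\{\delta_b>r\}$. Let $\theta:\HH\to\R$ be the orthogonal projection onto $w$, normalized by $\theta\circ T=\theta+1$. There is an integer $D\ge2$ such that:
\begin{enumerate}[(1)]
\item $|\theta|\le D$ on $H$, on $\beta^+$, and on $F^{-s}(\beta^-)$ and $F^s(E^-)$ for all $s\ge0$;
\item for $y\in\overline{E^+}$, the sequence $\theta(F^s(y))-ks$, $s\ge0$, varies by at most $D$.
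\end{enumerate}
To see this, note that $\theta$ is bounded on the $r$-neighborhood of the half-plane cut off by any wall of $V^\pm$ other than $w$, and that $(F_{V^\pm})_\#$ fixes this wall. By Lemma \ref{lem:oneway}, the iterates in (1) remain in such neighborhoods. So do the forward $F_{V^+}$-iterates of each set in the union defining $E^+$, which gives (2). The path $\beta=\beta^-\cup\beta^+$ joins ideal points on opposite sides of $w$, so it separates $\{\theta<-D\}$ from $\{\theta>D\}$.

Call an arc \emph{long} if it joins $E^-$ to $g^{-1}(L_b)$ and each of its points $y$ satisfies $F^{-s}(y)\in H$ for some $s\ge0$. We will use the following observation.
\begin{itemize}
\item[$(*)$] If $F^{-s}(y)\in R(w)$ with $s\ge0$, then $F^{-s-n}g^{-1}T^jF^n(y)\in H$ for all $j\in\Z$ and $n\ge0$.
\end{itemize}
Indeed, $F^{-s-n}g^{-1}T^jF^{n+s}$ is a deck transformation, and it sends $w$ to $F_\#^{-s-n}g^{-1}w\le v^-$. In particular, long arcs exist: apply $g^{-1}F^{n_0}$ to an arc of $R(w)$ from $T(x_0)$ to $x_0$.

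\begin{claim}\label{claim:double}
Let $\alpha$ be long. There are a subarc $\alpha'$ disjoint from $E^+$, an integer $m\le36D$ and a sign $\sigma$ with the following property. For both $j=4\sigma D$ and $j=9\sigma D$, the arc $F^m(\alpha')$ has a subarc $\alpha_j\subset\{|\theta-j|\le2D\}$ such that $g^{-1}T^{-j}F^{n_0}(\alpha_j)$ is long.
\end{claim}

\begin{proof}
By (1) and (2), $E^-$ is disjoint from $\overline{E^+}$. Let $\alpha'$ run from the end of $\alpha$ in $E^-$ to the first point $y$ of $\overline{E^+}$. By (2), we have $|\theta(F^m(y))|\ge11D$ for $m=12D$ or for $m=36D$. At the other end of $F^m(\alpha')$ we have $|\theta|\le D$. So, for the appropriate sign and both values of $j$, some subarc of $F^m(\alpha')$ crosses the strip $\{|\theta-j|\le2D\}$ from side to side without leaving it. This subarc meets $T^j\beta$ and $T^{j+1}\beta$.

It cannot meet $T^j\beta^-$ or $T^{j+1}\beta^-$. By (1), all backward iterates of these rays satisfy $|\theta|\ge3D-1>D$, so they never enter $H$. Hence there is a subarc $\alpha_j$ from $T^{j+1}\beta^+$ to $T^j\beta^+$. Its image under $g^{-1}T^{-j}F^{n_0}$ has the required ends, and it is long by $(*)$.
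\end{proof}

Start from a long arc $\alpha_0$ and apply the claim repeatedly. Each application, called a \emph{stage}, lasts at most $36D+n_0$ iterates and offers two choices. Take $2^n$ points of $\alpha_0$ that make all possible choices in the first $n$ stages and survive three further stages. At the first stage where the choices of two of them differ, their images under a common lift have $\theta$-coordinates at least $D$ apart.

During the first $n$ stages, these orbits project into a compact subset of $\Sigma$ that does not depend on $n$. To see this, consider a stage with choice $j$. Follow in time the wall that is in position $T^jv^+$ just before $g^{-1}T^{-j}$ is applied. At the beginning of the stage, this wall is one of the $T^iv^+$ and our point is outside $E^+$. So their signed distance is at most $r$. Two stages later the wall is $\le v^-$, and the point enters the region $\{|\theta|\ge2D\}$, which is disjoint from $H$. The signed distance has therefore become non-negative. At the first moment when it is non-negative, it is at most $r$, because $r\ge\kappa$. Thus the orbit returns within distance $r$ of $\RR$ at bounded intervals of time, which proves the assertion.

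By uniform continuity on this compact set, the following holds for small $\eta>0$. If two of our orbits start $\eta$-close in $\HH$ and their projections remain $\eta$-close, then they remain $\eta$-close in $\HH$. A fixed proportion of the $2^n$ points lie in one set of diameter $\eta$. Their projected orbits are therefore pairwise $\eta$-separated within $(36D+n_0)n$ iterates. This contradicts $h_{\rm top}(f)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Fix a lift $\widetilde x$ of $x$ and a lift $F$ of $f$. For each traversed wall $w$, cut $\Z$ just before the first $t$ with $\delta_w(\widetilde x,t)>r$. This gives at most $|\RR|+3$ intervals, and no wall is traversed within any one of them.

The domains are the vertices of a tree whose edges are the walls. The domains $V$ with $d(F^t(\widetilde x),F^t_\#V)\le r$ form a finite subtree $\mathcal T_t$. If $\mathcal T_s$ and $\mathcal T_t$ were disjoint, a wall separating them would be traversed between times $s$ and $t$. So the subtrees belonging to one interval meet pairwise, and by Helly's property they have a common vertex $V$. The definition of $\mathcal T_t$ does not depend on $F$, so we may take $F=F_V$.
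\end{proof}

\section{Taming a transverse foliation}\label{sec:tame}

In this section, $f$ is isotopic to the identity on $M$ and has no contractible fixed point. A half-leaf is \emph{tame} if it lies in a compact leaf, spirals onto a compact leaf, or eventually leaves every compact subset of $M$.

\begin{proposition}\label{prop:tame}
Let $K\subset M$ be compact. There are a transverse foliation, finitely many compact sets $W_i\subset\tM$ whose projections cover $K$, and points $x_i\in\tM$ such that:
\begin{enumerate}[\rm(i)]
\item $\tf^{-1}(z)\prec x_i\prec\tf(z)$ for all $z\in W_i$;
\item both half-leaves issuing from the projection of $x_i$ are tame.
\end{enumerate}
\end{proposition}

We will close up leaves by small perturbations, as in \cite{LC}. Since $M$ is not compact, we check directly that these preserve transversality. Fix a transverse foliation $\F$.

\begin{lemma}\label{lem:jump}
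Let $J:[-1,1]\to\tM$ be positively transverse, and let $\phi_s$ be the leaf of $J(s)$. The arc $J_\varepsilon=J([-\varepsilon,\varepsilon])$ cuts the strip $L(\phi_{-\varepsilon})\cap R(\phi_\varepsilon)$ into two components $\Delta^\pm$. If $\varepsilon>0$ is small, $\tf$ sends no point of either component into the other.
\end{lemma}

\begin{proof}
Put $O_\varepsilon=L(\phi_\varepsilon)\cap\tf(R(\phi_{-\varepsilon}))$. For $z\in O_0$, a transverse path from $\tf^{-1}(z)$ to $z$ crosses $\phi_0$, and hence $\phi_{\pm\varepsilon}$ for small $\varepsilon$. So every compact subset of the strip $O_0$ lies in $O_\varepsilon$ for small $\varepsilon$.

Fix $\eta>0$ with $\tf^{-1}(J_\eta)\subset R(\phi_{-\eta})$ and $\tf(J_\eta)\subset L(\phi_\eta)$. Join $J(\eta)$ to $\tf(J(-\eta))$ by an arc in $O_0$. For small $\varepsilon$, this arc lies in $O_\varepsilon$, and so do $J((\varepsilon,\eta])$ and $\tf(J([-\eta,-\varepsilon)))$. Hence there is an arc $\sigma$ from $J(\varepsilon)$ to $\tf(J(-\varepsilon))$ whose interior lies in $O_\varepsilon$.

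Form a line by following, in order, a ray in $R(\phi_{-\varepsilon})$, the arcs $J_\varepsilon$, $\sigma$ and $\tf(J_\varepsilon)$, and a ray in $\tf(L(\phi_\varepsilon))$. This line avoids $\Delta^\pm$ and $\tf(\Delta^\pm)$. Since $\tf$ preserves the orientation, $\Delta^+$ and $\tf(\Delta^+)$ lie on one side of it, and $\Delta^-$ and $\tf(\Delta^-)$ lie on the other.
\end{proof}

Take a chart centred at $p\in M$ in which the leaves are vertical, and a rectangle $B=[s_1,s_2]\times[-\eta,\eta]$. An \emph{alteration} of $\F$ in $B$ replaces the vertical segments of $B$ by the straight segments from $(s,-\eta)$ to $(h(s),\eta)$. Here $h$ is an increasing homeomorphism of $[s_1,s_2]$ with $h\ge{\rm id}$ or $h\le{\rm id}$.

\begin{lemma}\label{lem:alter}
Let $Q\subset\tM\times\tM$ be a compact set of pairs with $a\prec b$, and let $\phi_p$ be the leaf of $p$. Then $p$ has a neighborhood $U$ with the following property. Let $\F'$ be an alteration in a rectangle $B\subset U$, and assume that
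\begin{enumerate}[\rm(a)]
\item $\phi_p$ is disjoint from $B$, or
\item $\phi_p$ is not compact and one of its halves accumulates on $p$.
\end{enumerate}
Then $\F'$ is transverse, and its relation $\prec'$ satisfies $a\prec'b$ on $Q$.
\end{lemma}

\begin{proof}
By compactness, it is enough to prove the last assertion near one pair $(a,b)$. Join $a$ to $b$ by a transverse path, slid along the leaves so that it avoids the lifts of $p$ except possibly at its ends. Choose interior points $a_1$ and $b_1$ of the path in small flow boxes around $a$ and $b$. If $U$ is small, the part from $a_1$ to $b_1$ misses the lifts of $U$, and the two boxes are trivially foliated by $\F'$-leaves close to the old ones. So $a'\prec'a_1\prec'b_1\prec'b'$ for all $(a',b')$ near $(a,b)$.

After enlarging $Q$, we may assume that $\tf^{-1}(y)\prec'y\prec'\tf(y)$ for every $y$ over $B$. A lifted leaf of $\F'$ either is a leaf of $\F$ or contains such a point $y$. It is therefore a Brouwer line as soon as it is disjoint from its image.

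Suppose instead that a segment $\ell$ of an $\F'$-leaf has ends $z$ and $\tf(z)$. These ends are not over $B$, and $\ell$ crosses at least one lift of $B$. Apply Lemma \ref{lem:jump} to the horizontal arc through $p$, and take $U$ so small that $[s_1,s_2]\subset(-\varepsilon,\varepsilon)$. It suffices to find a lift $\widetilde B$ crossed by $\ell$ such that $\ell$ lies in the corresponding strip. Indeed, the corresponding arc $J_\varepsilon$ is transverse to $\F'$, so $\ell$ crosses it exactly once, and this contradicts Lemma \ref{lem:jump}.

In case (a), suppose that $B$ lies on the left of $\phi_p$; the other case is symmetric. Since $h-{\rm id}$ has constant sign, we can orient $\ell$ so that it moves only to the left across $\F$. Let $\widetilde B$ be the last lift it crosses. Then $\ell\subset R(\phi_\varepsilon)$. Moreover $\ell\subset L(\phi_0)$, because $\phi_0$ is also a leaf of $\F'$. So $\ell$ lies in the strip.

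In case (b), the recurrent half of $\phi_p$ crosses infinitely often some simple closed transversal $c$ that avoids $p$. We take $U$ disjoint from $c$. Only the points of a compact subset of $M$ have isotopy trajectories that meet $c$. So the number of lifts of $c$ separating a point from its image is bounded, say by $k$. Since $c$ is transverse to $\F'$, the interior of $\ell$ crosses at most $k$ lifts of $c$. But if $U$ is small, every $\F$-leaf segment that leaves $B$ and returns to it crosses $c$ more than $k$ times, because it follows a long segment of the recurrent half-leaf. Hence $\ell$ crosses only one lift of $B$, and it lies in the strip of that lift.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Since $\prec$ is open and $K$ is compact, we can find $W_i$ and $x_i$ satisfying (i). By Lemma \ref{lem:alter}, property (i) survives the alterations below. We show how to reduce the number of half-leaves in (ii) that are not tame.

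Let $\ell$ be one of them. Its limit set in $M$ is a non-empty union of leaves. None of these leaves is compact, since otherwise $\ell$ would spiral onto it. Let $Z$ be the union of the projections of the $x_i$, the tame half-leaves issuing from them, and the compact leaves onto which those spiral. The set $Z$ is closed. Take $p$ in the limit set of $\ell$.

If a half of $\phi_p$ accumulates on $p$, that half is not tame, and we move $p$ along it until $p\notin Z$. We then let $B$ be a small rectangle around $p$. Otherwise $\phi_p\cup Z$ meets a small flow box around $p$ only in the plaque of $p$. The plaques of $\ell$ accumulate on this plaque, and we let $B$ be a small rectangle on one side of it. In both cases we can arrange that Lemma \ref{lem:alter} applies, that $B\cap Z=\varnothing$, that $\ell$ crosses $B$ at least twice, and that $\ell$ avoids the vertical sides of $B$.

Say that $\ell$ runs upwards and that its first two crossings have abscissas $q_1>q_2$; the other cases are symmetric. The return map $\rho$ from the top of $B$ to its bottom is defined and increasing near $q_1$, and $\rho(q_1)=q_2$. For small $\xi>0$, choose $h\ge{\rm id}$ with
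\[
h(q_2)=q_1,\qquad h(q_1)=q_1+\xi,\qquad h(\rho(s))<s\ \text{ for } s\in(q_1,q_1+\xi].
\]
After this alteration, the fixed point $q_1$ of $h\circ\rho$ gives a compact leaf, and $\ell$ spirals onto it. The half-leaves in $Z$ are unchanged.
\end{proof}

\section{Gates and their words}\label{sec:gates}

We now assume also that $f$ has no topological horseshoe, and that $M$ is non-compact, has finite genus, and is neither a plane nor an annulus. Its end compactification $\hM$ is a closed surface. The isotopy extends to $\hM$ and fixes the ends. Fix a compact set $K\subset M$ and a finite set $P_0$ of ends.

\subsection{Gates}

Apply Proposition \ref{prop:tame}. The leaves through the projections of the $x_i$, together with the compact leaves onto which they spiral, are the \emph{selected leaves}. Choose a finite set of ends $P'\supset P_0$ such that:
\begin{itemize}
\item every half of a selected leaf that goes to infinity converges to a point of $P'$;
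\item no compact selected leaf is contractible in $M'=\hM\setminus P'$;
\item $M'$ has negative Euler characteristic.
\end{itemize}
The second condition can be met because a disk of $\hM$ bounded by a leaf contains an end.

Give $M'$ a complete hyperbolic metric of finite area. Let $\Pi$ be its universal cover, $G$ the deck group, and $\bar f$ the lift of $f$ given by the isotopy. The map $\bar f$ may have fixed points over the ends that we have filled in. The lifts to $\Pi$ of the selected leaves are the \emph{gates}. A gate is \emph{periodic} if it covers a compact leaf. The following properties are immediate.

\begin{enumerate}[(G1)]
\item The gates are disjoint lines, and transverse trajectories cross them only from right to left. Hence $\bar f(\oL(\lambda))\subset L(\lambda)$ for every gate $\lambda$, and the gates met by a trajectory are totally ordered.
\item Let $\lambda$ be a gate and $\gamma$ a compact path. The elements $h\in G$ for which $h\lambda$ meets $\gamma$ are covered by a finite set and finitely many cosets $\Stab(\psi)h_0$, where $\psi$ is a periodic gate meeting $\gamma$.
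\item There are finitely many compact sets $W_i\subset\Pi$ and gates $\lambda^i$ such that the \emph{boxes} $hW_i$, $h\in G$, cover the preimage of $K$. If $z\in hW_i$, then $\bar f^{-1}(z)\in R(h\lambda^i)$ and $\bar f(z)\in L(h\lambda^i)$.
\end{enumerate}

\subsection{Forcing}

A pair of gates $(\lambda,\mu)$ is \emph{admissible} if some orbit goes from $R(\lambda)$ to $L(\mu)$. It is \emph{repeatable} if there is $g\in G$ such that $\mu\le g\lambda$ and $(\lambda,g\mu)$ is admissible. We will use the sets
\[
A_\lambda=\bigcup_{n\ge0}\bar f^{\,n}(R(\lambda)),\qquad B_\mu=\bigcup_{n\ge0}\bar f^{-n}(L(\mu)).
\]
They are open, connected and invariant, and they meet exactly when $(\lambda,\mu)$ is admissible. Part (i) below is the forcing lemma of \cite{LT18}.

\begin{lemma}\label{lem:forcing}
\begin{enumerate}[\rm(i)]
\item If two admissible pairs $(\lambda,\mu)$ and $(\lambda',\mu')$ cross, then $(\lambda,\mu')$ is admissible.
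\item An admissible pair does not contain two pairs, possibly equal, one of which crosses a $G$-translate of the other.
\item Two repeatable pairs never cross.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Otherwise the connected open sets $A_\lambda\cup L(\mu)$ and $B_{\mu'}\cup R(\lambda')$ would be disjoint. The cyclic order of the four half-planes forbids this.

(ii) Otherwise the admissible pair $(\lambda,\mu)$ itself crosses some $(g\lambda,g\mu)$. Let $\gamma$ be a piece of transverse trajectory from $\lambda$ to $\mu$. By (G1), each of $\gamma$ and $g\gamma$ avoids the end gates of the other, so their intersection number is $\pm1$. Both paths lie in the preimage of $M$, which is covered by $\tM$. The intersection number is the sum of those of a fixed lift $\widetilde\gamma\subset\tM$ with all the lifts of $g\gamma$. So some lift has non-zero intersection number with $\widetilde\gamma$. Each of these two lifts avoids the end leaves of the other, so their pairs of end leaves cross. This contradicts Theorem \ref{thm:horseshoe}.

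(iii) Suppose that $(\lambda,\mu)$ and $(\lambda',\mu')$ cross and are repeated by $g$ and $h$ respectively. Then the admissible pairs $(\lambda,g\mu)$ and $(g\lambda',gh\mu')$ cross. By (i), $(\lambda,gh\mu')$ is admissible. We have $\mu\le g\lambda<g\mu'\le gh\lambda'$, so this pair contains both $(\lambda,\mu)$ and $gh(\lambda',\mu')$. This contradicts (ii).
\end{proof}

Gates cannot detect motion along a compact leaf. The next lemma bounds that motion.

\begin{lemma}\label{lem:confine}
Let $\psi$ be a periodic gate whose stabilizer is generated by a hyperbolic element $T$. Let $(\lambda,\mu)$ be repeatable, with $\lambda<\psi<\mu$. Suppose that $R(\lambda)$ and $L(\mu)$ do not accumulate on the two ideal ends of $\psi$. Then these ends have neighborhoods $U^-$ and $U^+$ such that no orbit meets two of the sets $U^-$, $U^+$, $R(\lambda)$.
\end{lemma}

\begin{proof}
The half-planes $T^j\oR(\lambda)$ are pairwise disjoint, since if two were nested, $R(\lambda)$ would accumulate on an end of $\psi$. They are ordered along $\psi$ according to $j$. The same holds for the $T^j\oL(\mu)$.

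Let $h$ repeat $(\lambda,\mu)$. For $k\ge2$, the pair $(\lambda,T^kh\mu)$ contains $T^kh(\lambda,\mu)$ and also $(\lambda,T^k\mu)$, which crosses $T(\lambda,\mu)$. By Lemma \ref{lem:forcing}(ii), it is not admissible. The same is true for $k\le-2$. Consequently the connected invariant open set $E=A_\lambda\cup B_{h\mu}$ is disjoint from $T^kE$ whenever $|k|\ge2$.

The set $E$ contains a line $\beta$ that starts in $R(\lambda)$ and ends in $L(h\mu)$. This line separates the two ends of $\psi$. Take $k$ large, and let $H^\pm$ be the component of $\Pi\setminus E$ that contains $T^{\pm k}E$. Both components are invariant, and they lie on opposite sides of $\beta$. The component $H^\pm$ contains the side of $T^{\pm k}\beta$ that faces away from $\beta$, which is a neighborhood of an end of $\psi$. Since $R(\lambda)\subset E$, the lemma follows.
\end{proof}

\subsection{Words}

Fix a selected leaf $\phi$. If $\phi$ is compact and separates $M'$, a trajectory meets it at most once; we leave this case aside.

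A \emph{chain} is an increasing sequence of gates over $\phi$ such that no gate over $\phi$ lies between two consecutive terms. When $\phi$ is not compact, we also require that no periodic gate lies between them. A \emph{letter} is the $G$-orbit of a chain with three terms. The \emph{word} of a chain $(\lambda_0,\dots,\lambda_{n+1})$ consists of the $n$ letters centred at $\lambda_1,\dots,\lambda_n$. Two consecutive terms have trivial common stabilizer, so a non-empty word determines its chain up to $G$.

A word is admissible, or repeatable, if the pair formed by the ends of its chain is. Two words \emph{cross} if suitable representatives of these pairs cross. By Lemma \ref{lem:forcing}, two subwords of an admissible word never cross, and neither do two repeatable words. If $u$ occurs in an admissible word at two positions that differ by more than $|u|$, then $u$ is repeatable. A family of words is \emph{non-crossing} if no two members, equal or not, cross.

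\begin{lemma}\label{lem:letters}
Non-crossing families of letters have bounded cardinality.
\end{lemma}

\begin{proof}
If $\phi$ is compact, put $M''=M'$. Otherwise let $M''$ be the component containing $\phi$ of the complement in $M'$ of the compact selected leaves. In both cases $M''$ has finite type and $\phi$ is properly embedded in it. Cut $M''$ along $\phi$. The $G$-orbits of two-term chains correspond to homotopy classes of arcs joining the two copies of $\phi$, with ends free to slide along them. Classes whose lifts are never linked have disjoint simple representatives. So a non-crossing family involves boundedly many classes.

If $\phi$ is not compact, a letter is determined by its two classes. If $\phi$ is compact, the letters with two given classes are represented by $(\lambda_0,\lambda_1,T^k\lambda_2)$, where $T$ generates $\Stab(\lambda_1)$. Two of them cross as soon as their exponents differ by at least $2$.
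\end{proof}

Hence the set $\mathcal A$ of repeatable letters is finite. Consider the subshift of those words in $\mathcal A^\Z$ all of whose finite subwords are admissible. We call its minimal subsets the \emph{minimal sets} of $\phi$, and we let $\LL$ be the set of finite words that occur in them. Every word of $\LL$ is repeatable.

Choose a representative of each $G$-orbit of two-term chains, and a point $o\in\Pi$. For a chain $(\lambda_n)_{n\in\Z}$ of a minimal set, let $g_n\in G$ send the appropriate representative to $(\lambda_n,\lambda_{n+1})$. The increments $g_n^{-1}g_{n+1}$ belong to a finite set.

\begin{lemma}\label{lem:minimal}
There are finitely many minimal sets, and each is of one of the following types.
\begin{itemize}
\item[\rm(S)] Each of its chains is invariant under a non-trivial element of $G$ that represents a power of a compact selected leaf or of a loop around a puncture.
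\item[\rm(L)] For each chain, $R(\lambda_{-n})$ and $L(\lambda_n)$ shrink to two distinct ideal points. The geodesics joining these points project to an oriented compact minimal lamination of $M'$. The points $g_no$ stay close to the geodesic and advance along it at a linear rate, with uniform constants.
\end{itemize}
Laminations of type {\rm(L)} do not cross, even if they come from different selected leaves.
\end{lemma}

\begin{proof}
If $\phi$ is compact, its gates lie at bounded distance from a locally finite family of geodesics with pairwise distinct ends. The half-planes then shrink as stated.

Otherwise, each gate consists of a compact middle segment and two tails. Each tail lies in a \emph{collar}, by which we mean a horoball or a fixed neighborhood of a periodic gate. In the disk model, only finitely many middle segments and collars exceed a given Euclidean diameter, and only finitely many collars have a given ideal end. So the half-planes shrink to distinct points, unless infinitely many $\lambda_n$ have the same tail in one collar. In that event, these $\lambda_n$ lie in one orbit of the cyclic stabilizer of the collar. For some $g$ in this stabilizer and some $a$, the increasing sequence $(g^l\lambda_a)$ then contains infinitely many of them. Every gate over $\phi$ between two terms of a chain belongs to the chain, so $g$ shifts a half of the chain. By minimality, $g$ preserves the whole chain. This is type (S). Such a chain is determined by the collar and the choice of an end of $\phi$, so there are finitely many minimal sets of this type.

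Now suppose that the half-planes shrink. If two of the resulting geodesics crossed, long subchains would give crossing repeatable pairs, contrary to Lemma \ref{lem:forcing}(iii). No geodesic arises with both orientations, since no orbit goes from $L(\lambda_0)$ to $R(\lambda_0)$. If we normalize by $g_0=1$, the geodesic depends continuously on the word. By compactness and equivariance, the points $g_no$ stay at bounded distance from it. The displacement of their projections is a continuous cocycle that tends to $+\infty$ for every word, so by compactness it grows at a uniform linear rate. We thus obtain an oriented compact lamination, which is minimal because the subshift is.

A geodesic determines its chain. So distinct minimal sets of $\phi$ give distinct non-crossing minimal laminations, and there are only finitely many of these.
\end{proof}

\begin{proposition}\label{prop:cut}
Every admissible word is a concatenation of a bounded number of words, each of which is a single letter or belongs to $\LL$.
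\end{proposition}

\begin{proof}
The letters of an admissible word form a non-crossing family, and a letter that occurs three times is repeatable. By Lemma \ref{lem:letters}, only boundedly many positions carry letters outside $\mathcal A$. So it suffices to treat words over $\mathcal A$.

\smallskip
\emph{Step 1. Let $b\ne b'$ be letters, and let $x,y$ be non-empty words that can be followed by both. If $xb$ does not cross $yb'$ and $xb'$ does not cross $yb$, then one of $x,y$ is a suffix of the other.}

Place the chains of $x$ and $y$ so that their last two gates coincide. The letters $b$ and $b'$ add gates $\mu$ and $\mu'$ with disjoint left sides. If neither word is a suffix of the other, the chains also diverge backwards, at gates $\nu$ and $\nu'$ with disjoint right sides. A common gate separates $\nu,\nu'$ from $\mu,\mu'$. Hence either $(\nu,\mu)$ crosses $(\nu',\mu')$, or $(\nu,\mu')$ crosses $(\nu',\mu)$.

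\smallskip
\emph{Step 2. A non-empty word $u\notin\LL$ occurs boundedly many times in any admissible word over $\mathcal A$.}

A \emph{return word} is a word that contains $u$ exactly twice, as a prefix and as a suffix. Consider a non-crossing family of return words and the tree of their prefixes. A branching vertex begins with $u$ and contains no other occurrence of $u$. So no branching vertex is a proper suffix of another. By Step 1, each pair of letters branches at one vertex at most. The family therefore has at most $|\mathcal A|^2+1$ members.

This has two consequences. An admissible word contains boundedly many distinct return words, and there are finitely many repeatable return words. A return word that occurs $|u|+3$ times in an admissible word is repeatable. So, in any admissible word, all but boundedly many returns to $u$ have bounded length. If the number of occurrences of $u$ were unbounded, a limit would give a point of the subshift in which $u$ occurs with bounded gaps. Then $u$ would occur in a minimal set.

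\smallskip
\emph{Step 3. An admissible word does not contain two subwords, separated by at least one letter, that cross words of the same minimal set.}

Suppose that the subwords give pairs $(\lambda,\mu)$ and $(\lambda_2,\mu_2)$ with $\mu\le\lambda_2$. Suppose that the first crosses a pair $(\nu,\rho)$ of the minimal set, and that the second crosses a word $v$ of it. By minimality, we can prolong the chain of $(\nu,\rho)$ backwards to a gate $\nu^-$ such that $v$ occurs between $\nu^-$ and $\nu$. The admissible pairs $(\nu^-,\rho)$ and $(\lambda,\mu_2)$ cross, so $(\nu^-,\mu_2)$ is admissible. It contains an occurrence of $v$ as well as $(\lambda_2,\mu_2)$. This contradicts Lemma \ref{lem:forcing}(ii).

\smallskip
\emph{Step 4.} Write the given word greedily as $x_1b_1\cdots x_nb_nx_{n+1}$. Here each $x_i$ is empty or in $\LL$, each $b_i$ is a letter, and $x_ib_i\notin\LL$. We must bound $n$. By Step 2, boundedly many $x_i$ are empty. By Step 3 and Lemma \ref{lem:minimal}, boundedly many $x_ib_i$ cross a word of $\LL$.

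For each remaining index, choose $b_i'$ with $x_ib_i'\in\LL$. For fixed $(b,b')$, consider all non-empty words $x$ such that $xb'\in\LL$ and $xb$ is a word outside $\LL$ that crosses no word of $\LL$. By Step 1, the shortest of them, say $x_*$, is a suffix of all the others. So each remaining index with $(b_i,b_i')=(b,b')$ gives an occurrence of the fixed word $x_*b\notin\LL$. Step 2 bounds the number of these.
\end{proof}

\section{Tracking in the identity class}\label{sec:identity}

Rails and tracking are defined on any complete hyperbolic surface of finite type just as on $\Sigma$.

\begin{theorem}\label{thm:identity}
Let $M$ be a non-compact connected oriented surface of finite genus. Let $f$ be isotopic to the identity on $M$, with no contractible fixed point and no topological horseshoe. Let $K\subset M$ be compact, let $P_0$ be a finite set of ends, and let $\iota:\hM\setminus P_0\to Y$ be an embedding into a complete oriented hyperbolic surface of finite type.

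For $x\in M$, lift to $\HH=\widetilde Y$ the image under $\iota$ of the whole isotopy trajectory of $x$, and let $y_t$ be its position at time $t\in\Z$. There are constants $N$, $C$ and a lamination $\Lambda\subset Y$ such that, for every $x$, the integers split into at most $N$ intervals $J$ for which
\[
(y_t\,:\,t\in J,\ f^t(x)\in K)\quad\text{is $C$-tracked by }\Lambda.
\]
The lamination $\Lambda$ is a finite union of compact orientable minimal laminations, obtained by straightening curves in the image of $\iota$.
\end{theorem}

\begin{proof}
If $M$ is a plane, the sequences have bounded diameter. We treat the annulus at the end, and otherwise use the setting of Section \ref{sec:gates}. It is enough to treat finite intervals of time with uniform constants. The general case follows by taking limits of the cutting points and of the rails.

Let $\gamma:\R\to\Pi$ be a transverse trajectory, with orbit $z_t=\gamma(t)$. A \emph{visit} is an integer $t$ such that $z_t$ lies over $K$. For each visit, choose a box containing $z_t$, and let $\psi(t)$ be its gate. By (G3), $\gamma$ meets $\psi(t)$ at a time in $(t-1,t+1)$.

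\begin{claim}\label{claim:position}
There is a constant $C_0$ with the following property. If $(\lambda_n)$ is a chain of a minimal set, the orbit meets $R(\lambda_{k-1})$, and $\lambda_k\le\psi(t)\le\lambda_{k+1}$, then $d(z_t,g_ko)\le C_0$.
\end{claim}

\begin{proof}
Up to $G$ there are finitely many possibilities for $(\lambda_{k-1},\dots,\lambda_{k+2})$, so we fix one. Apply (G2) to a transverse path from $\lambda_k$ to $\lambda_{k+1}$. If the chain lies over a non-compact leaf, this path meets no periodic gate. Then only finitely many boxes can occur.

Otherwise, we must also consider the boxes $T^jh_0W_i$, where $T$ generates the stabilizer of one of finitely many periodic gates $\psi$ with $\lambda_k\le\psi\le\lambda_{k+1}$. Each side of $\psi$ contains a gate with two distinct ideal ends, so $T$ is hyperbolic. Two periodic gates have the same ends or no end in common. If $\psi$ had the ends of $\lambda_{k-1}$, so would $\lambda_k$, which is impossible. The same applies to $\lambda_{k+2}$. Thus Lemma \ref{lem:confine} applies to $\psi$ and the repeatable pair $(\lambda_{k-1},\lambda_{k+2})$. It bounds $|j|$.
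\end{proof}

Say that an interval of times is \emph{guided} by a minimal set if there are a chain of that set and a non-decreasing sequence $k(t)$ such that $d(z_t,g_{k(t)}o)\le C_1$ for all its visits. The uniform constant $C_1$ is fixed in the next proof.

\begin{claim}\label{claim:guided}
Every finite interval splits into boundedly many intervals, each of which is guided or contains at most one visit.
\end{claim}

\begin{proof}
List the selected leaves as $\phi^1,\dots,\phi^m$, with the compact ones first. Call $[a,b]$ \emph{$i$-free} if $\gamma([a,b])$ meets no gate over $\phi^1,\dots,\phi^i$. An $m$-free interval has no visits except possibly its ends. So it suffices to split an $(i-1)$-free interval into boundedly many intervals that are singletons, guided or $i$-free.

The gates over $\phi^i$ met during such an interval form a finite admissible chain. If it has at most two terms, mark them. Otherwise cut its word as in Proposition \ref{prop:cut}, and mark the two ends of the chain and the centres of the first and last letters of each piece. Remove as singletons the integers within distance $1$ of the times at which marked gates are met.

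Each remaining interval is $i$-free, or lies between marked gates $\lambda_p<\lambda_q$ such that $(\lambda_{p-1},\dots,\lambda_{q+1})$ extends to a chain of a minimal set. In the second case, every visit has an index $k\in[p,q)$ with $\lambda_k\le\psi(t)\le\lambda_{k+1}$, and Claim \ref{claim:position} applies. We have $\psi(t)<\psi(t')$ whenever $t'\ge t+2$, and visits at consecutive times are a bounded distance apart. So we may replace the indices by their running maximum, at the cost of enlarging $C_0$ to a constant $C_1$.
\end{proof}

Next we make the minimal sets disjoint. Represent each set of type (L) by its lamination. Represent each set of type (S) by the corresponding simple closed geodesic or by a small horocycle of $M'$. The only possible crossings are between the closed geodesic of a compact selected leaf and a lamination of type (L).

When this happens, a periodic gate $\psi$ separates the ideal ends of some chain of type (L). For large $n$, admissibility gives $\lambda_{-n}<\psi<\lambda_n$, and Lemma \ref{lem:confine} applies. Translating along $\psi$, we see that an orbit cannot have two points near $\psi$ that are far from each other. So intervals guided by the set of type (S) have visits of uniformly bounded diameter, and we discard that set. The remaining representatives are pairwise disjoint or equal.

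Finally we pass to $Y$. Let $\widetilde\iota:\Pi\to\HH$ lift the restriction of $\iota$ to $M'$. In a guided interval, $y_t$ is at bounded distance from $\widetilde\iota(g_{k(t)}o)$. There are two cases.
\begin{itemize}
\item If the representative is a closed curve, its image is a simple closed curve of $Y$. It is contractible, or isotopic to a horocycle or to a simple closed geodesic. Accordingly, the sequence $\widetilde\iota(g_no)$ is bounded or moves monotonically along a rail, up to a bounded error.
\item Otherwise the representative has a closed transversal $c$, which the leaves cross in one direction and, by minimality, at bounded intervals. The intersection number with $\iota(c)$ is a homomorphism on $\pi_1(Y)$. It grows linearly along the images of the $g_n$, and it is bounded by an affine function of the displacement in $\HH$. So the sequences $\widetilde\iota(g_no)$ are uniform quasi-geodesics. Their geodesics depend continuously on the word, and the homomorphism orients them consistently.
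\end{itemize}
All these geodesics lie at bounded distance from lifts of disjoint simple curves in the image of $\iota$. So they do not cross, and they form the required lamination $\Lambda$.

If $M$ is an annulus, take $\Pi=\tM$ with an invariant metric. A compact selected leaf then has a single gate. Every chain over a non-compact leaf has the form $\lambda,T\lambda,T^2\lambda,\dots$ for a generator $T$ of $G$. Both claims hold with these periodic chains, without using Lemma \ref{lem:confine}, and the only representative needed is the core curve.
\end{proof}

\section{Proof of Theorem \ref{thm:A} and Corollary \ref{cor:C}}\label{sec:final}

We return to the notation of the introduction. Up to deck transformations there are finitely many domains. Fix one of them, $V$, and put $Y=\Sigma_V$. By \S\ref{sec:lifts}, the map $f_V$ has no horseshoe. Any isotopy from the identity to $f_V$ lifts to one that ends at $F_V$, because $\Stab(V)$ has trivial centre. Compact laminations of $Y$ lie in its convex core $V/\Stab(V)$. Hence laminations chosen for the different domains project, together with $\RR$, to a lamination of $\Sigma$.

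\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $K_V\subset Y$ be the compact set of points that lie over $K$ and within distance $r$ of the core. By Theorem \ref{thm:B}, it suffices to track the orbit segments of $f_V$ that are contained in $K_V$. Let $X\subset Y$ and an isotopy be given by Theorem \ref{thm:max}.

\smallskip
\emph{Covering the fixed points.} A component of $X$ that meets $K_V$ projects into a non-essential component of $\Fix(f)\cap\Sigma$. So it lies in the interior of a closed disk of $Y$, and so does some compact open subset of $X$ containing it. Cover $X\cap K_V$ by finitely many disjoint subsets of this kind. Thicken them to disjoint compact subsurfaces with boundary disjoint from $X$, and fill these in to disks. The disks are disjoint or nested. The maximal ones are disjoint closed disks $D_j$ whose boundaries avoid $X$ and whose interiors cover $X\cap K_V$.

Points of $X$, and components of $Y\setminus X$ contained in some $D_j$, give lifted orbits of bounded diameter. Only finitely many other components meet $K_V$. Let $M$ be one of them. It is not compact, by the Lefschetz theorem. From now on we consider only the disks with $\partial D_j\subset M$; the others are disjoint from $M$.

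Choose a compact set $K'\subset M$ such that every point of $(K_V\cap M)\setminus K'$ has its isotopy trajectory inside one $D_j$. Along a segment contained in $K_V$, the lifted orbit stays in one lifted disk between successive visits to $K'$. So it is enough to track these visits.

\smallskip
\emph{Choosing the embedding.} The closure $\widehat D_j$ of $M\cap D_j$ in $\hM$ is a closed disk. The ends of $M$ outside the $\widehat D_j$ form a compact totally disconnected set. Cover it by the interiors of finitely many disjoint closed disks, each containing an end, that avoid the $\widehat D_j$ and the isotopy trajectories of the points of $K'$. Let $P_0$ contain one end from each of these disks.

Then $\hM\setminus P_0$ is homeomorphic to the complement of these disks, by a homeomorphism that is the identity outside a small neighborhood of them. Identifying each $\widehat D_j$ with $D_j$, we obtain an embedding
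\[
\iota:\hM\setminus P_0\longrightarrow M\cup\bigcup_jD_j\subset Y.
\]
It changes the trajectories of our segments only inside the disks $D_j$. Theorem \ref{thm:identity}, applied to $K'$, therefore tracks these segments. Different components $M$ give embeddings with disjoint images, so their laminations do not cross. We obtain a lamination $\Lambda_K\subset Y$ that works for $K$.

\smallskip
\emph{Independence of $K$.} Discard from $\Lambda_K$ every minimal component along which the tracked pieces have bounded diameter, and enlarge $C$ accordingly. Let $K_1\supset K$ be another compact set as in the theorem. Each remaining component of $\Lambda_K$ tracks pieces of arbitrarily large diameter, and consecutive points of a piece are a bounded distance apart. Cut these pieces as prescribed for $K_1$. We find arbitrarily long leaf segments of the component whose ends lie within a fixed distance of a single rail of $\Lambda_{K_1}$.

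These rails are eventually not horocycles, because a geodesic joining distant points of a horocycle goes deep into the cusp. In the limit, the component shares a leaf with $\Lambda_{K_1}$. By minimality, $\Lambda_K\subset\Lambda_{K_1}$. The number of minimal components is bounded, so the laminations $\Lambda_K$ stabilize.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:C}]
By Theorem \ref{thm:B}, the forward orbit eventually has a home domain $V$. The lift $F_V$ has no fixed point, so by Brouwer's theorem its orbits leave every compact subset of $\HH$. Let $K$ be the closed $r$-neighborhood of the core of $Y$ with small open cusp neighborhoods removed. Choose these so small that the isotopy trajectories starting in them stay in a fixed family of disjoint larger cusp neighborhoods. Apply Theorem \ref{thm:identity} with $M=Y$ and $\iota={\rm id}$.

If the forward orbit visits $K$ finitely many times, its lift eventually stays in one horoball. It then converges to the parabolic point of that horoball.

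Otherwise, the last interval given by Theorem \ref{thm:identity} contains infinitely many visits, which form an unbounded sequence. They follow a rail monotonically, so they converge to an ideal point $\xi$ that is parabolic or is an endpoint of a leaf. Between two visits, the lifted orbit lies in a horoball at bounded distance from the earlier one. A horoball that occurs infinitely often is based at $\xi$, and any sequence of distinct ones shrinks to $\xi$. So the whole forward orbit converges to $\xi$. The argument for backward orbits is the same.
\end{proof}

\begin{thebibliography}{Han99}

\bibitem[BCL]{BCL} F. B\'eguin, S. Crovisier and F. Le Roux, \emph{Fixed point sets of isotopies on surfaces}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem[Boy]{Boy} P. Boyland, \emph{Topological methods in surface dynamics}, Topology Appl. \textbf{58} (1994).

\bibitem[CB]{CB} A. Casson and S. Bleiler, \emph{Automorphisms of surfaces after Nielsen and Thurston}, Cambridge University Press, 1988.

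\bibitem[FH03]{FH03} J. Franks and M. Handel, \emph{Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. \textbf{7} (2003).

\bibitem[FH12]{FH12} J. Franks and M. Handel, \emph{Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. \textbf{16} (2012).

\bibitem[GGL]{GGL} A. Garc\'ia-Sassi, P.-A. Guih\'eneuf and P. Lessa, \emph{Geodesic tracking and the shape of ergodic rotation sets}, arXiv:2312.06249.

\bibitem[GM]{GM} P.-A. Guih\'eneuf and E. Militon, \emph{Homotopic rotation sets for higher genus surfaces}, preprint, 2022.

\bibitem[GT1]{GT1} P.-A. Guih\'eneuf and F. A. Tal, \emph{Bounded deviations in higher genus I: closed geodesics}, arXiv:2511.14222.

\bibitem[GT2]{GT2} P.-A. Guih\'eneuf and F. A. Tal, \emph{Bounded deviations in higher genus II: minimal laminations}, arXiv:2511.14226.

\bibitem[Han86]{Han86} M. Handel, \emph{Zero entropy surface diffeomorphisms}, unpublished preprint, 1986.

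\bibitem[Han99]{Han99} M. Handel, \emph{A fixed-point theorem for planar homeomorphisms}, Topology \textbf{38} (1999).

\bibitem[KY]{KY} J. Kennedy and J. A. Yorke, \emph{Topological horseshoes}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem[KT]{KT} A. Koropecki and F. A. Tal, \emph{Area-preserving irrotational diffeomorphisms of the torus with sublinear diffusion}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[LC]{LC} P. Le Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. IH\'ES \textbf{102} (2005).

\bibitem[LT18]{LT18} P. Le Calvez and F. A. Tal, \emph{Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. \textbf{212} (2018).

\bibitem[LT22]{LT22} P. Le Calvez and F. A. Tal, \emph{Topological horseshoes for surface homeomorphisms}, Duke Math. J. \textbf{171} (2022); arXiv:1803.04557.

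\bibitem[Sch]{Sch} N. Schuback, \emph{A foliated viewpoint on homotopy Brouwer theory}, arXiv:2512.07510.

\bibitem[Vui]{Vui} L. Vuillon, \emph{On the number of return words in infinite words constructed by interval exchange transformations}, Pure Math. Appl. \textbf{18} (2007).

\end{thebibliography}

\end{document}
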